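\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PROB}{\mathbb{P}}
\newcommand{\inr}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\remark}{\medskip\noindent{\bf Remark.}\ \ }

\title{Robust mean estimation under higher moments:\\ approaching the trimmed mean in polynomial time}
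\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If a random vector in $\R^d$ has $q>2$ moments, the multivariate trimmed mean tolerates the corruption of an $\eta$-fraction of the sample at the optimal cost $\eta^{1-1/q}$, but no efficient way of computing it is known. We construct polynomial-time estimators that attain this rate up to a factor $d^{1/32+\eps}$ for $q=4$, and up to $d^{1/8-1/(4q)+\eps}$ for every even $q\ge4$. Nothing is assumed about the distribution beyond its moments. Up to $d^\eps$, these factors are the fourth root and the square root of the best ones previously known. They come from new approximation algorithms for the $2\to q$ norm of a matrix.
\end{abstract}

\section{Introduction}

Let $X$ be a random vector in $\R^d$ with mean $\mu$ and covariance matrix $\Sigma$, and let $\lambda_1$ be the largest eigenvalue of $\Sigma$. A statistician wants to estimate $\mu$ from independent copies $X_1,\dots,X_N$ of $X$. Before she sees them, an adversary examines the sample and replaces up to $\eta N$ of its points by vectors of his choice. We denote the result by $\wt X_1,\dots,\wt X_N$.

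Lugosi and Mendelson \cite{LM21} solved the statistical side of this problem. Their multivariate trimmed mean satisfies, with probability at least $1-\delta$,
\begin{equation}\label{eq:LM}
\|\wh\mu-\mu\|\le C\left(\sqrt{\frac{\Tr(\Sigma)}{N}}+\sqrt{\frac{\lambda_1\log(2/\delta)}{N}}+\sqrt{\lambda_1\eta}\right).
\end{equation}
The last term does not vanish as the sample grows, and trimming has the valuable property that this term shrinks when the tails of $X$ are lighter. Write $\ol X=X-\mu$ and, for $q>2$,
\[
\sigma_q=\sup_{v\in S^{d-1}}\big(\E|\inr{\ol X,v}|^q\big)^{1/q}.
\]
Then trimming replaces $\sqrt{\lambda_1\eta}$ by $\sigma_q\eta^{1-1/q}$, which is the optimal order; see Oliveira and Resende \cite{OR}.

The trimmed mean treats every direction separately, and its naive implementation takes exponential time. The authors of \cite{LM21} asked for efficient estimators with optimal accuracy under minimal assumptions. For \eqref{eq:LM} itself such estimators are now known \cite{DKP20,DL22}. For the rate $\eta^{1-1/q}$ they are not. The known ways of attaining it need either the covariance matrix or a sum-of-squares proof of the moment bound. This leaves the following question.

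\begin{tcolorbox}
Suppose only that $\sigma_q$ is finite, and allow a sample size and a running time that are polynomial in $d$ and $1/\eta$. What is the smallest factor $K$ for which the error
\[
K\sigma_q\,\eta^{1-1/q}
\]
can be guaranteed, whatever the distribution and whatever the adversary does?
\end{tcolorbox}

Removing the points of large norm gives $K$ of order $\sqrt d$. The best answer known to us is the recent bound $K=O(d^{1/4-1/(2q)})$ of Hopkins and Tiegel \cite{HT26}, which is $O(d^{1/8})$ for four moments. We prove that, for every fixed $\eps>0$, one may take
\begin{equation}\label{eq:main}
K=O\big(d^{\frac1{32}+\eps}\big)\ \text{ if } q=4,
\qquad\text{and}\qquad
K=O\big(d^{\frac18-\frac1{4q}+\eps}\big)\ \text{ for every even } q\ge4 .
\end{equation}
The first two terms of \eqref{eq:LM} are kept intact; Theorem \ref{thm:est} gives the precise statement. Since
\[
d^{1/32}\eta^{3/4}=\sqrt\eta\,\big(\eta d^{1/8}\big)^{1/4},
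\]
four moments suffice to beat the rate $\sqrt\eta$ in polynomial time as soon as $\eta\le d^{-1/8-\eps}$. The earlier bound does so only for $\eta$ below $d^{-1/2}$. The same method estimates the covariance matrix in operator norm, with contamination term $d^{1/16+\eps}\sigma_4^2\sqrt\eta$.

The obstacle in all these problems is to find a \emph{heavy direction}: given $a_1,\dots,a_N\in\R^d$, a unit vector $v$ that nearly maximizes $\sum_i\inr{a_i,v}^q$. This is the problem of approximating the $2\to q$ norm of the matrix with rows $a_i$. Our main contribution, Theorems \ref{thm:q} and \ref{thm:four}, is a pair of deterministic algorithms that solve it within the factors \eqref{eq:main}, for every matrix.

The algorithms do not look for the maximizer $v$ itself. They build tensors $W$ that are correlated with a tensor power $v^{\otimes k}$. Because the $2\to q$ norm is multiplicative, every such tensor obeys a norm inequality unless one of its one-dimensional sections is a heavy direction. For $q=4$ we find an operation on $W$ that improves its correlation, per tensor factor, for as long as no sufficiently heavy direction has appeared. A correlation cannot exceed $1$, so one must appear.

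We do not settle the boxed question. The factors in \eqref{eq:main} still grow with the dimension, we do not claim that their exponents are optimal, and the degree of the polynomial running time grows quickly as $\eps\to0$.

\subsection*{Related work}

Polynomial-time estimators satisfying \eqref{eq:LM} are due to Depersin and Lecu\'e \cite{DL22} and to Diakonikolas, Kane and Pensia \cite{DKP20}. The latter article also obtains $\eta^{1-1/q}$ when the covariance is the identity. For unknown covariance, Kothari, Steinhardt and Steurer \cite{KSS18} and Hopkins and Li \cite{HL18} reach this rate when the moment bound has a low-degree sum-of-squares proof. Such proofs exist for sub-Gaussian distributions \cite{DHPT25} and for log-concave ones \cite{St26}. For general distributions, Hopkins and Li \cite{HL19} showed that several natural ways of beating $\sqrt\eta$ by a dimension-free bound would refute the small-set expansion hypothesis.

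The complexity of the $2\to q$ norm was studied by Barak, Brand\~ao, Harrow, Kelner, Steurer and Zhou \cite{BBHKSZ12}. They ruled out constant-factor approximation of the $2\to4$ norm in polynomial time under the exponential time hypothesis. In the special case of finding a sparse vector in a $d$-dimensional subspace, Barak, Kelner and Steurer \cite{BKS14} obtained a factor $O(d^{1/3})$ for the fourth power of the $2\to4$ norm; on that scale our factor is $d^{1/8+\eps}$. The work closest to ours is \cite{HT26}, which treats arbitrary matrices and derives the consequences for robust estimation. Its bounds come with sum-of-squares proofs, and we make no such claim for ours.

Several of our tools are old. Lemma \ref{lem:section} is an algorithmic reading of the multiplicativity of $2\to q$ norms, which goes back at least to Beckner \cite{Be75} and is used for gap amplification in \cite{BBHKSZ12}. Testing a tensor square on the identity matrix is familiar from quantum information theory \cite{HW08}. Spectral algorithms built from networks of tensors were developed for random inputs, for instance by Moitra and Wein \cite{MW19}. The passage from heavy directions to estimators uses the filtering method \cite{DKKLMS17,DHL19} and a minimax argument in the style of \cite{SCV18,DKP20}. The new ingredients are the two constructions in Sections \ref{sec:q} and \ref{sec:four} and their worst-case analysis.

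\medskip
Section \ref{sec:q} treats a general even $q$, where the argument is short. Section \ref{sec:main} contains the sharper result for four moments and the estimator. These two results are proved in Sections \ref{sec:proof4} and \ref{sec:proofest}.

\section{Heavy directions for an even moment}\label{sec:q}

We write $\|\cdot\|$ for the Euclidean norm of a vector or a tensor, so that for a matrix it is the Hilbert--Schmidt norm, and $\|\cdot\|_\op$ for the operator norm. Matrices are identified with tensors in the usual way. The letters $c,C,C_0,C_1$ stand for positive absolute constants. Running times count arithmetic operations, and the spectral decomposition of a symmetric matrix is treated as a polynomial-time primitive.

Fix an even integer $q\ge4$ and vectors $a_1,\dots,a_N\in\R^d$, not all zero. For $\bi=(i_1,\dots,i_k)\in[N]^k$ put $a_\bi=a_{i_1}\otimes\cdots\otimes a_{i_k}$, and for $Z\in(\R^d)^{\otimes k}$ put
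\[
\|Z\|_a=\Big(\sum_{\bi\in[N]^k}\inr{a_\bi,Z}^q\Big)^{1/q}.
\]
The quantity to be approximated is
\[
\Lambda=\max_{v\in S^{d-1}}\|v\|_a .
\]

Regard $Z$ as a $k$-linear form, and let $e_1,\dots,e_d$ be the standard basis. A \emph{section} of $Z$ is a vector in $\R^d$ of the form
\[
Z(a_{i_1},\dots,a_{i_{j-1}},\,\cdot\,,e_{l_{j+1}},\dots,e_{l_k}),\qquad 1\le j\le k .
\]
There are at most $k(N+d)^{k-1}$ sections. The \emph{best section} of a finite list of tensors is the unit vector $u$ that maximizes $\|u\|_a$ among their normalized nonzero sections.

\begin{tcolorbox}
{\bf Heavy direction, general $q$.} The parameter is an integer $n\ge1$. Set $m=n(q-2)+1$.
\begin{description}
\item{$(1)$} Let $T:(\R^d)^{\otimes(q-1)}\to\R^d$ be given by $TZ=\sum_i\inr{a_i^{\otimes(q-1)},Z}\,a_i$. Starting from $T_0=\Id$, define
\[
T_{j+1}=T\big(T_j\otimes\Id^{\otimes(q-2)}\big),\qquad \Gamma_j=T_jT_j^\top .
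\]
\item{$(2)$} View $W=T_n^\top T_n$ as an element of $(\R^d)^{\otimes 2m}$. Let $U$ be a top unit eigenvector of
\[
S=\sum_{\bi\in[N]^{2m}}\inr{a_\bi,W}^{q-2}\,a_\bi a_\bi^\top .
\]
\item{$(3)$} Return the best section of $\Gamma_0,\dots,\Gamma_n,W,U$.
\end{description}
\end{tcolorbox}

\begin{theorem}\label{thm:q}
The procedure runs in time $(N+d)^{O(qn)}$ and returns a unit vector $u$ with
\[
\Lambda\le d^{\frac18-\frac1{4q}+\frac1{16qn}}\,\|u\|_a .
\]
\end{theorem}

\subsection{Proof of Theorem \ref{thm:q}}

The following lemma is the only way in which the output of either of our procedures enters its analysis.

\begin{lemma}\label{lem:section}
Let $Z\in(\R^d)^{\otimes k}$. If $\|y\|_a\le\kappa\|y\|$ for every section $y$ of $Z$, then $\|Z\|_a\le\kappa^k\|Z\|$.
\end{lemma}

\begin{proof}
Let $Z_{i_1\dots i_j}\in(\R^d)^{\otimes(k-j)}$ be obtained by inserting $a_{i_1},\dots,a_{i_j}$ in the first $j$ arguments of $Z$. Fix $i_1,\dots,i_{j-1}$ and write $Z_{i_1\dots i_{j-1}}=\sum_\beta y_\beta\otimes e_\beta$, where $e_\beta$ runs over the standard basis of $(\R^d)^{\otimes(k-j)}$. Each $y_\beta$ is a section. By the triangle inequality in $\ell_{q/2}$,
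\[
\sum_{i}\|Z_{i_1\dots i_{j-1}i}\|^q
=\sum_i\Big(\sum_\beta\inr{a_i,y_\beta}^2\Big)^{q/2}
\le\Big(\sum_\beta\|y_\beta\|_a^2\Big)^{q/2}
\le\kappa^q\|Z_{i_1\dots i_{j-1}}\|^q .
\]
Sum over $i_1,\dots,i_{j-1}$ and combine the resulting inequalities for $j=1,\dots,k$.
\end{proof}

The bound on the running time is immediate from the sizes of the arrays. Put $\kappa=\|u\|_a$, so that Lemma \ref{lem:section} applies to all the tensors in step $(3)$. We estimate $\|S\|_\op$ from above in terms of $\kappa$ and from below in terms of $\Lambda$.

By definition,
\[
\Gamma_{j+1}=T\big(\Gamma_j\otimes\Id^{\otimes(q-2)}\big)T^\top
=\sum_{i,i'}(a_i^\top\Gamma_ja_{i'})\inr{a_i,a_{i'}}^{q-2}\,a_ia_{i'}^\top .
\]
Take the inner product with $\Gamma_{j+1}$ and apply H\"older's inequality. Since $\Gamma_0=\Id$ has norm $\sqrt d$,
\[
\|\Gamma_{j+1}\|^2\le\|\Gamma_{j+1}\|_a\|\Gamma_j\|_a\|\Gamma_0\|_a^{q-2}
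\le\kappa^{2q}d^{(q-2)/2}\,\|\Gamma_{j+1}\|\,\|\Gamma_j\| .
\]
The matrices $W$ and $\Gamma_n$ have the same nonzero eigenvalues, so $\|W\|=\|\Gamma_n\|\le\kappa^{2qn}d^{m/2}$. Using H\"older's inequality again, together with $n(q-2)=m-1$, we get
\begin{equation}\label{eq:Sup}
\|S\|_\op=\sum_\bi\inr{a_\bi,W}^{q-2}\inr{a_\bi,U}^2\le\|W\|_a^{q-2}\|U\|_a^2
\le\kappa^{2qm}\|W\|^{q-2}\le\kappa^{2q(2m-1)}d^{m(q-2)/2}.
\end{equation}

For the lower bound, let $v\in S^{d-1}$ satisfy $\|v\|_a=\Lambda$, and put $V=v^{\otimes2m}$. The Lagrange condition at $v$ reads $Tv^{\otimes(q-1)}=\Lambda^qv$. It follows that $T_nv^{\otimes m}=\Lambda^{qn}v$, and therefore
\[
\inr{W,V}=\Lambda^{2qn}.
\]
The tensor power of the Lagrange condition is $\sum_\bi\inr{a_\bi,V}^{q-1}a_\bi=\Lambda^{2qm}V$. In other words, the numbers $p_\bi=\Lambda^{-2qm}\inr{a_\bi,V}^q$ form a probability vector, and
\[
\inr{W,V}=\sum_{\bi:\,p_\bi>0}p_\bi\,\frac{\inr{a_\bi,W}}{\inr{a_\bi,V}} .
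\]
As $q-2$ is even, Jensen's inequality yields
\[
\inr{W,V}^{q-2}\le\Lambda^{-2qm}\sum_\bi\inr{a_\bi,V}^2\inr{a_\bi,W}^{q-2}\le\Lambda^{-2qm}\|S\|_\op .
\]
Hence $\|S\|_\op\ge\Lambda^{2q(2m-1)}$. Comparison with \eqref{eq:Sup} gives $\Lambda\le d^\theta\kappa$, where
\[
\theta=\frac{m(q-2)}{4q(2m-1)}=\frac{q-2}{8q}+\frac{q-2}{8q(2m-1)}\le\frac18-\frac1{4q}+\frac1{16qn}.
\]
This proves the theorem. \qed

\section{Four moments, and robust estimation}\label{sec:main}

For $q=4$, Theorem \ref{thm:q} gives the exponent $1/16$. Its proof builds one correlated tensor and uses it once. The next result is obtained by repeatedly turning a correlated tensor into a better one.

\begin{theorem}\label{thm:four}
Let $q=4$ and $n\ge1$. The procedure of Section \ref{sec:four} runs in time $(N+d)^{O((2n)^{2n})}$ and returns a unit vector $u$ with
\[
\Lambda\le2\log_2(8d)\;d^{\frac1{32}+\frac5{32n}}\,\|u\|_a .
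\]
\end{theorem}

We now state the statistical consequence. Fix $q$ and $n$, choose the procedure of Theorem \ref{thm:q} or that of Theorem \ref{thm:four}, and let $K\ge1$ be the factor multiplying $\|u\|_a$ in that theorem.

\begin{theorem}\label{thm:est}
Let $q\ge4$ be even and let $X$ be any random vector in $\R^d$ with $\sigma_q<\infty$. Let $\delta\in(0,1)$ and $\eta\le c$, and assume that
\[
\eta N\ge\max\{d^q,\log(8/\delta)\}.
\]
With probability at least $1-\delta$, the estimators of Section \ref{sec:estimator} satisfy
\begin{align}
\|\wh\mu-\mu\|&\le C\left(\sqrt{\frac{\Tr(\Sigma)}N}+\sqrt{\frac{\lambda_1\log(8/\delta)}N}+K\sigma_q\,\eta^{1-1/q}\right),\label{eq:mean}\\
\|\wh\Sigma-\Sigma\|_\op&\le C\sigma_q^2\left(\frac{d+\sqrt{\log(8/\delta)}}{\sqrt N}+K^2\eta^{1-2/q}\right).\label{eq:cov}
\end{align}
They require no knowledge of $\Sigma$ or $\sigma_q$. For fixed $q$ and $n$ they are computed in time polynomial in $N$.
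\end{theorem}

Taking $n$ large in terms of $\eps$ gives \eqref{eq:main}.

\remark
Nothing is lost by assuming $\eta N\ge\log(8/\delta)$ in \eqref{eq:mean}. In the opposite case the last term of \eqref{eq:LM} is dominated by the second, and the estimator of \cite{DKP20} is already optimal. The condition $\eta N\ge d^q$ is a real restriction, and we have not tried to minimize it.

\subsection{The procedure for four moments}\label{sec:four}

Let $q=4$. We first replace the quartic form by a trilinear one. Put $H_1=H_3=\R^d$ and $H_2=\R^d\otimes\R^d$. Define
\[
B=\Big(\sum_i(a_i\otimes a_i)(a_i\otimes a_i)^\top\Big)^{1/2},
\qquad F(x,y,z)=\inr{y,B(x\otimes z)}
\]
for $(x,y,z)\in H_1\times H_2\times H_3$. The index of $H_s$ records which argument is meant, even when two of the spaces coincide.

A trilinear form $G$ on $H_1\times H_2\times H_3$ extends, by taking its $k$-th tensor power, to $H_1^{\otimes k}\times H_2^{\otimes k}\times H_3^{\otimes k}$. We keep the letter $G$ for the extension. Inserting $W\in H_s^{\otimes k}$ as the $s$-th argument leaves a bilinear form, which we regard as an operator $G[W]$ acting as follows:
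\[
G[W]:H_{3-s}^{\otimes k}\to H_3^{\otimes k}\quad\text{if }s\in\{1,2\},
\qquad
G[W]:H_1^{\otimes k}\to H_2^{\otimes k}\quad\text{if }s=3 .
\]
The procedure has three components.

\medskip\noindent{\bf Pieces.}
Let $F_j=F[e_j]$ for $e_j\in H_3$, and let $\cK=F[\Id]$ for $\Id\in H_3^{\otimes2}$. As a map on matrices, $\cK(Z)=\sum_jF_jZF_j^\top$. Let $\rho>0$ be the norm of $\cK$ as an operator between Hilbert--Schmidt spaces, and let $\cK^*$ be its adjoint. Solve the linear system
\begin{equation}\label{eq:Z}
Z_1=\Id+\frac{\cK^*(Z_2)}{2\rho},\qquad Z_2=\Id+\frac{\cK(Z_1)}{2\rho}
\end{equation}
for matrices $Z_1$ on $H_1$ and $Z_2$ on $H_2$. The map $(Z_1,Z_2)\mapsto(\cK^*(Z_2),\cK(Z_1))$ has norm $\rho$ and preserves positive semidefiniteness. The Neumann series therefore shows that the solution is unique, that $Z_s\succeq\Id$, and that $\|Z_s\|\le2\sqrt{d+d^2}<4d$.

Put $L=\lceil\log_2(4d)\rceil$. For $0\le j<L$, let $P_{s,j}$ be the spectral projection of $Z_s$ for the interval $[2^j,2^{j+1})$. The \emph{pieces} of $F$ are the $L^2$ forms
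\begin{equation}\label{eq:piece}
G(x,y,z)=F(P_{1,j}x,P_{2,l}y,z),\qquad 0\le j,l<L .
\end{equation}
Their sum is $F$.

\medskip\noindent{\bf The ring map.}
Let $G$ be a piece, $s\in\{1,2\}$ and $W\in H_s^{\otimes k}$. Put $S=G[W]$. For $\xi\in H_{3-s}^{\otimes k}$ we have $S\xi\in H_3^{\otimes k}$, so we may define
\[
A(\xi)=G[S\xi]:H_1^{\otimes k}\to H_2^{\otimes k}.
\]
The tensor $\cR_G(W)\in H_{3-s}^{\otimes2nk}$ is determined by
\begin{equation}\label{eq:ring}
\inr{\cR_G(W),\xi_1\otimes\cdots\otimes\xi_{2n}}
=\Tr\Big(A(\xi_1)^\top A(\xi_2)\cdots A(\xi_{2n-1})^\top A(\xi_{2n})\Big).
\end{equation}

\medskip\noindent{\bf Inspection.}
The procedure keeps a list of tensors over $\R^d$. Let $G(x,y,z)=F(Px,P'y,z)$ for orthogonal projections $P,P'$; this covers $F$ and all its pieces. To \emph{inspect} an operator $G[W]$, with $W\in H_s^{\otimes k}$, compute a pair of top unit singular vectors. Together with $W$ they form a triple $(U_1,U_2,U_3)$ with $U_s=W$ and $G(U_1,U_2,U_3)=\|G[W]\|_\op$. Add $P^{\otimes k}U_1$ and $U_3$ to the list.

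\begin{tcolorbox}
{\bf Heavy direction, $q=4$.} The parameter is an integer $n\ge1$.
\begin{description}
\item{$(1)$} Inspect $\cK=F[\Id]$ and compute the pieces of $F$.
\item{$(2)$} For each piece $G$, start from $W_0=\Id\in H_1^{\otimes2}$ and repeat the following for $t=0,\dots,2n-1$. Put $S_t=G[W_t]$. Inspect $S_t$ and $G[S_tS_t^\top]$, where $S_tS_t^\top$ is viewed as a tensor over $H_3$. Set $W_{t+1}=\cR_G(W_t)$.
\item{$(3)$} Return the best section of the tensors in the list.
\end{description}
\end{tcolorbox}

The tensors $W_t$ alternate between tensor powers of $H_1$ and of $H_2$.

\subsection{The estimator}\label{sec:estimator}

We start from a rough estimate $\wh\mu_0$. By \cite{DKP20}, there is a polynomial-time estimator that takes $\eta$, $\delta$ and the corrupted sample as input and satisfies \eqref{eq:LM} with probability at least $1-\delta$. It applies to every distribution with a covariance matrix, provided that $\eta+\log(2/\delta)/N$ is below an absolute constant. Let $\wh\mu_0$ be this estimator, run with $\delta/4$ in place of $\delta$.

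\begin{tcolorbox}
{\bf Mean and covariance estimator.}
\begin{description}
\item{$(1)$} Put $z_i=\wt X_i-\wh\mu_0$ and start from the weights $w=(1,\dots,1)$.
\item{$(2)$} Given $w$, let $a_i=(w_i/N)^{1/q}z_i$. If all $a_i$ vanish, put $\kappa(w)=0$ and go to $(3)$. Otherwise let $u$ be the direction returned by the chosen procedure, and put $\kappa(w)=\|u\|_a$ and $\tau_i=\inr{z_i,u}^q$. Repeat this step with the new weights
\[
w_i'=w_i\Big(1-\frac{\tau_i}{\max\{\tau_j:w_j>0\}}\Big).
\]
\item{$(3)$} Among the weight vectors visited that satisfy $\sum_i(1-w_i)\le20\eta N$, select one with the smallest $\kappa(w)$. Put $p_i=w_i/\sum_jw_j$ and return
\[
\wh\mu=\sum_ip_i\wt X_i,\qquad\wh\Sigma=\sum_ip_i(\wt X_i-\wh\mu)(\wt X_i-\wh\mu)^\top .
\]
\end{description}
\end{tcolorbox}

Every update turns a positive weight into zero, so there are at most $N$ updates.

\section{Proof of Theorem \ref{thm:four}}\label{sec:proof4}

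All tensors that occur have order $O((2n)^{2n})$, which gives the running time. Let $u$ be the output and $\kappa=\|u\|_a$. We begin with two bounds on the operators $G[W]$, one in the operator norm and one in the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:op}
Every inspected operator $G[W]$, with $W\in H_s^{\otimes k}$, satisfies $\|G[W]\|_\op\le\kappa^{2k}\|W\|$. In particular, $\rho\le\kappa^4\sqrt d$.
\end{lemma}

\begin{proof}
For $U,U'\in(\R^d)^{\otimes k}$, the definition of $B$ and the Cauchy--Schwarz inequality give
\[
\|F(U,\cdot,U')\|^2=\sum_\bi\inr{a_\bi,U}^2\inr{a_\bi,U'}^2\le\|U\|_a^2\|U'\|_a^2 .
\]
Let $(U_1,U_2,U_3)$ be the triple produced by the inspection. Since $P^{\otimes k}U_1$ and $U_3$ are in the list, Lemma \ref{lem:section} shows that
\[
\|G[W]\|_\op=G(U_1,U_2,U_3)\le\|P^{\otimes k}U_1\|_a\,\|U_2\|\,\|U_3\|_a\le\kappa^{2k}\|U_1\|\,\|U_2\|\,\|U_3\| .
\]
One of the three tensors is $W$ and the other two have norm $1$. The last assertion is the case $G=F$, $W=\Id$, $k=2$.
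\end{proof}

\begin{lemma}\label{lem:hs}
For every piece $G$ there are $b_1,b_2>0$ with $b_1b_2=4\rho$ such that
\[
\|G[W]\|\le b_s^k\|W\|\qquad\text{for all }s\in\{1,2\},\ k\ge1\text{ and }W\in H_s^{\otimes k}.
\]
\end{lemma}

\begin{proof}
Let $G$ be as in \eqref{eq:piece}. Take $x\in H_1$ and put $x'=P_{1,j}x$. We have $P_{2,l}\preceq2^{-l}Z_2$, and $\cK^*(Z_2)\preceq2\rho Z_1$ by \eqref{eq:Z}. Since $\cK^*$ preserves order,
\[
\|G[x]\|^2=\sum_{r=1}^d\|P_{2,l}F_rx'\|^2=\inr{x',\cK^*(P_{2,l})x'}\le2^{1-l}\rho\,\inr{x',Z_1x'}\le4\rho\,2^{j-l}\|x\|^2 .
\]
Exchanging the roles of $H_1$ and $H_2$ gives $\|G[y]\|^2\le4\rho\,2^{l-j}\|y\|^2$ for $y\in H_2$. This is the case $k=1$, with $b_1^2=4\rho2^{j-l}$ and $b_2^2=4\rho2^{l-j}$.

For general $k$, the map $W\mapsto G[W]$ is the $k$-th tensor power of a linear map between Euclidean spaces, and operator norms of such maps multiply.
\end{proof}

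If $\|v\|=1$ and $\|v\|_a=\Lambda$, then $\|F(v,\cdot,v)\|=\Lambda^2$. As $F$ is the sum of $L^2$ pieces, there is a piece $G$ for which
\begin{equation}\label{eq:gamma}
\gamma:=\max_{\|x\|=\|y\|=\|z\|=1}G(x,y,z)\ge\frac{\Lambda^2}{L^2}.
\end{equation}
Fix this piece and a maximizing triple $(x_1,x_2,x_3)$. Neither is known to the procedure, which is why it tries every piece. By maximality, inserting two of the three vectors in $G$ leaves the linear functional $\gamma\inr{x_s,\cdot}$ in the remaining argument. Taking tensor powers,
\begin{equation}\label{eq:crit}
G(U_1,U_2,U_3)=\gamma^k\inr{U_s,x_s^{\otimes k}}
\qquad\text{whenever }U_r=x_r^{\otimes k}\text{ for both }r\ne s .
\end{equation}

For a nonzero $W\in H_s^{\otimes k}$, define its \emph{correlation per factor}
\[
\alpha(W)=\left(\frac{|\inr{W,x_s^{\otimes k}}|}{\|W\|}\right)^{1/k}\in[0,1].
\]
The next proposition is the main step of the proof.

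\begin{proposition}\label{prop:ring}
Let $W=W_t\in H_s^{\otimes k}$, $t<2n$, be one of the tensors computed for the piece $G$, and suppose that $\inr{W,x_s^{\otimes k}}\ne0$. Then $W'=\cR_G(W)$ is nonzero and
\[
\alpha(W')\ge\frac{\gamma^2}{\kappa^3\sqrt{b_s}\;d^{1/(2n)}}\;\alpha(W).
\]
\end{proposition}

\begin{proof}
Let $S$ and $A(\cdot)$ be as in the definition of the ring map. We bound the numerator and the denominator of $\alpha(W')$ separately.

Put $\xi=x_{3-s}^{\otimes k}$. We use \eqref{eq:crit} twice, first in the third argument and then in the $s$-th:
\[
\inr{x_2^{\otimes k},A(\xi)x_1^{\otimes k}}
=G(x_1^{\otimes k},x_2^{\otimes k},S\xi)
=\gamma^k\inr{S\xi,x_3^{\otimes k}}
=\gamma^{2k}\inr{W,x_s^{\otimes k}}.
\]
When all the arguments in \eqref{eq:ring} equal $\xi$, the trace is a sum of even powers of singular values. Hence
\begin{equation}\label{eq:num}
\inr{W',x_{3-s}^{\otimes2nk}}=\Tr\Big(\big(A(\xi)^\top A(\xi)\big)^n\Big)\ge\|A(\xi)\|_\op^{2n}
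\ge\Big(\gamma^{2k}\,|\inr{W,x_s^{\otimes k}}|\Big)^{2n}>0 .
\end{equation}

Next let $(f_\beta)$ be an orthonormal basis of $H_{3-s}^{\otimes k}$, and define
\[
\cA=\sum_\beta A(f_\beta)\otimes A(f_\beta)=G\Big[\sum_\beta Sf_\beta\otimes Sf_\beta\Big]=G[SS^\top].
\]
This is an operator from $H_1^{\otimes2k}$ to $H_2^{\otimes2k}$. Square \eqref{eq:ring}, use $(\Tr M)^2=\Tr(M\otimes M)$, and let each $\xi_j$ run over the basis independently. Since $H_1^{\otimes 2k}$ has dimension $d^{2k}$, we obtain
\[
\|W'\|^2=\Tr\big((\cA^\top\cA)^n\big)\le d^{2k}\|\cA\|_\op^{2n}.
\]
Both $\cA$ and $S$ have been inspected. By Lemmas \ref{lem:op} and \ref{lem:hs},
\begin{equation}\label{eq:key}
\|\cA\|_\op\le\kappa^{4k}\|SS^\top\|\le\kappa^{4k}\|S\|_\op\|S\|\le\kappa^{6k}b_s^k\|W\|^2 .
\end{equation}
Therefore
\begin{equation}\label{eq:den}
\|W'\|\le d^k\Big(\kappa^{3k}b_s^{k/2}\|W\|\Big)^{2n}.
\end{equation}
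Divide \eqref{eq:num} by \eqref{eq:den} and take the root of order $2nk$.
\end{proof}

\remark
The gain over Theorem \ref{thm:q} comes from \eqref{eq:key}. Only $\|SS^\top\|$ is needed there, so one of the two copies of $S$ can be bounded in the operator norm, which is free of the dimension. This is why $\sqrt{b_s}$, and not $b_s$, appears in the proposition.

\medskip
We can now finish the proof of Theorem \ref{thm:four}. The initial tensor $W_0=\Id$ has $\inr{W_0,x_1\otimes x_1}=1$ and $\|W_0\|=\sqrt d$, so $\alpha(W_0)=d^{-1/4}$. Of the $2n$ applications of the ring map, $n$ have $s=1$ and $n$ have $s=2$. Proposition \ref{prop:ring} thus gives
\[
1\ge\alpha(W_{2n})\ge d^{-1/4}\left(\frac{\gamma^4}{\kappa^6\sqrt{b_1b_2}\;d^{1/n}}\right)^n .
\]
By Lemmas \ref{lem:op} and \ref{lem:hs}, $\sqrt{b_1b_2}=2\sqrt\rho\le2\kappa^2d^{1/4}$. Consequently
\[
\gamma^4\le2\kappa^8d^{\frac14+\frac5{4n}}.
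\]
Finally, $\Lambda^8\le L^8\gamma^4$ by \eqref{eq:gamma}, and $L\le\log_2(8d)$. Taking eighth roots proves the theorem. \qed

\section{Proof of Theorem \ref{thm:est}}\label{sec:proofest}

Write $\sigma=\sigma_q$, which we may assume to be positive, and $\ol X_i=X_i-\mu$. Minkowski's inequality, applied to the sum of the squared coordinates, gives
\begin{equation}\label{eq:strong}
\E\|\ol X\|^q\le d^{q/2}\sigma^q .
\end{equation}
In particular $\Tr(\Sigma)\le d\sigma^2$, and also $\lambda_1\le\sigma^2$. The assumptions on $\eta$ and $N$ then imply that, with probability at least $1-\delta/4$,
\begin{equation}\label{eq:pilot}
\|\wh\mu_0-\mu\|\le C_0\sigma .
\end{equation}

We use two standard inequalities; see \cite[Chapters 6 and 12]{BLM13}. First, let $Z=\sup_f\sum_if(Y_i)$, where the $Y_i$ are independent and the functions take values in $[0,1]$. Then
\begin{equation}\label{eq:selfb}
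\PROB(Z\ge\E Z+t)\le\exp\Big(-\frac{t^2}{2\E Z+2t/3}\Big).
\end{equation}
Second, consider a class of functions with $|h|\le b$ and $\E h(\ol X)^2\le s^2$. By Talagrand's inequality and symmetrization, with probability at least $1-e^{-t}$,
\begin{equation}\label{eq:tal}
\sup_h\Big|\frac1N\sum_ih(\ol X_i)-\E h(\ol X)\Big|
\le C\left(\E\sup_h\Big|\frac1N\sum_i\eps_ih(\ol X_i)\Big|+s\sqrt{\frac tN}+\frac{bt}N\right).
\end{equation}
Here and below, the $\eps_i$ are independent random signs.

The first lemma says that the sample has a large uncorrupted part whose moments are comparable to those of $X$.

\begin{lemma}\label{lem:good}
With probability at least $1-2e^{-\eta N}$, for any action of the adversary there is $g\in[0,1]^N$ that vanishes at the corrupted indices and satisfies
\[
\sum_i(1-g_i)\le10\eta N,\qquad\sup_{v\in S^{d-1}}\frac1N\sum_ig_i\inr{\ol X_i,v}^q\le6\sigma^q .
\]
\end{lemma}

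\begin{proof}
Define $R$ by $R^q=d^{q/2}\sigma^q/\eta$. Let $Y_i=\ol X_i$ if $\|\ol X_i\|\le R$, and $Y_i=0$ otherwise. By \eqref{eq:strong}, $\E\|Y_i\|^{2q}\le d^q\sigma^{2q}/\eta$.

Let $\cF$ be the convex hull of the functions $y\mapsto\inr{y,v}^q/\sigma^q$, $v\in S^{d-1}$, and put
\[
Z=\sup_{f\in\cF}\sum_i\min\{\eta f(Y_i),1\}.
\]
Every $f\in\cF$ is nonnegative and has $\E f(Y_i)\le1$. Symmetrization and the contraction principle \cite{LT91} give
\[
\E Z\le\eta N+\frac{2\eta}{\sigma^q}\,\E\Big\|\sum_i\eps_iY_i^{\otimes q}\Big\|
\le\eta N+2\sqrt{\eta Nd^q}\le3\eta N .
\]
By \eqref{eq:selfb}, $Z\le6\eta N$ with probability at least $1-e^{-\eta N}$. Moreover $\PROB(\|\ol X\|>R)\le\eta$ by \eqref{eq:strong}. So \eqref{eq:selfb} also shows that, with probability at least $1-e^{-\eta N}$, at most $3\eta N$ of the $\ol X_i$ have norm above $R$. Assume that both events occur.

Given $f\in\cF$, let $g_i$ be the indicator of $f(Y_i)\le1/\eta$. Then
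\[
\sum_i(1-g_i)\le6\eta N\qquad\text{and}\qquad\frac1N\sum_ig_if(Y_i)\le6 .
\]
The last sum is bilinear in $g$ and $(f(Y_i))_{i\le N}$. The vectors $g\in[0,1]^N$ with $\sum_i(1-g_i)\le 6\eta N$ form a compact convex set, and so do the vectors $(f(Y_i))_{i\le N}$. By the minimax theorem, one such $g$ works for all $f\in\cF$ at once. It remains to set $g_i=0$ at the corrupted indices and wherever $\|\ol X_i\|>R$. This removes a further weight of at most $4\eta N$.
\end{proof}

Assume from now on that \eqref{eq:pilot} and the conclusion of Lemma \ref{lem:good} hold. With $C_1=2+C_0$, the triangle inequality gives
\begin{equation}\label{eq:gz}
\frac1N\sum_ig_i\inr{z_i,v}^q\le(C_1\sigma)^q\qquad\text{for all }v\in S^{d-1}.
\end{equation}

\begin{lemma}\label{lem:filter}
The weights selected in step $(3)$ of the estimator satisfy $\kappa(w)\le2C_1\sigma$.
\end{lemma}

\begin{proof}
Consider an update $w\to w'$ made when $\kappa(w)>2C_1\sigma$. By \eqref{eq:gz},
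\[
\sum_ig_iw_i\tau_i\le N(C_1\sigma)^q\le\tfrac12N\kappa(w)^q=\tfrac12\sum_iw_i\tau_i .
\]
Since $w_i-w_i'$ is proportional to $w_i\tau_i$, it follows that
\[
\sum_i(w_i-w_i')\le2\sum_i(1-g_i)(w_i-w_i').
\]
Let $w^*$ be the first weight vector visited with $\kappa(w^*)\le2C_1\sigma$. It exists because the iteration ends with $\kappa=0$. Summing the last inequality over the updates that precede $w^*$, we get
\[
\sum_i(1-w_i^*)\le2\sum_i(1-g_i)\le20\eta N .
\]
So $w^*$ is eligible in step $(3)$, and the selected vector has $\kappa(w)\le\kappa(w^*)$.
\end{proof}

The heavy-direction theorem now converts a bound in the one direction that was found into a bound in every direction. For the selected weights,
\[
\sup_{v\in S^{d-1}}\Big(\frac1N\sum_iw_i\inr{z_i,v}^q\Big)^{1/q}\le K\kappa(w)\le2C_1K\sigma .
\]
If $c\le1/40$ then $\sum_iw_i\ge N/2$. Using \eqref{eq:pilot}, we find an absolute constant $C\ge1$ such that, with $M=CK\sigma$,
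\begin{equation}\label{eq:pmom}
\sum_ip_i\inr{\wt X_i-\mu,v}^q\le M^q\qquad\text{for all }v\in S^{d-1}.
\end{equation}
Furthermore, the measure $\sum_ip_i\delta_{\wt X_i}$ is within $21\eta$ of the empirical measure of $X_1,\dots,X_N$ in total variation.

It remains to compare the weighted moments with trimmed moments of the clean sample. Put $Q=M\eta^{-1/q}$, and let $\phi$ be the truncation of a real number to $[-Q,Q]$. Fix $j\in\{1,2\}$ and $v\in S^{d-1}$. For every real $t$,
\[
|t^j-\phi(t)^j|\le t^q/Q^{q-j}.
\]
By \eqref{eq:pmom}, truncation changes $\sum_ip_i\inr{\wt X_i-\mu,v}^j$ by at most $M^q/Q^{q-j}=\eta Q^j$. As $\sigma\le M$, it changes $\E\inr{\ol X,v}^j$ by at most the same amount. After truncation, passing from the weighted corrupted sample to the clean sample costs at most $42\eta Q^j$. Hence
\begin{equation}\label{eq:compare}
\sup_{v\in S^{d-1}}\Big|\sum_ip_i\inr{\wt X_i-\mu,v}^j-\E\inr{\ol X,v}^j\Big|\le44\eta Q^j+D_j,
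\end{equation}
where
\[
D_j=\sup_{v\in S^{d-1}}\Big|\frac1N\sum_i\phi(\inr{\ol X_i,v})^j-\E\phi(\inr{\ol X,v})^j\Big| .
\]

The level $Q$ is deterministic, so we may apply \eqref{eq:tal} with $b=Q^j$ and $t=\log(8/\delta)\le\eta N$. The function $\phi(\inr{\cdot,v})^j$ is a contraction of $\inr{\cdot,v}^j$ that fixes zero. The Rademacher term is therefore at most
\[
2\,\E\Big\|\frac1N\sum_i\eps_i\ol X_i^{\otimes j}\Big\|\le2\sqrt{\frac{\E\|\ol X\|^{2j}}N}.
\]
For $j=1$ we may take $s^2=\lambda_1$, and for $j=2$ we may take $s=\sigma^2$. By \eqref{eq:strong}, $\E\|\ol X\|^4\le d^2\sigma^4$. So, with probability at least $1-\delta/4$,
\[
D_1\le C\left(\sqrt{\frac{\Tr(\Sigma)}N}+\sqrt{\frac{\lambda_1t}N}+\eta Q\right),
\qquad
D_2\le C\left(\sigma^2\,\frac{d+\sqrt t}{\sqrt N}+\eta Q^2\right).
\]

Since $\eta Q=CK\sigma\eta^{1-1/q}$, inequality \eqref{eq:compare} with $j=1$ is \eqref{eq:mean}. With $j=2$ it gives \eqref{eq:cov} for the matrix
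\[
\sum_ip_i(\wt X_i-\mu)(\wt X_i-\mu)^\top=\wh\Sigma+(\wh\mu-\mu)(\wh\mu-\mu)^\top .
\]
By \eqref{eq:mean}, $\|\wh\mu-\mu\|^2\le C(\sigma^2(d+t)/N+\eta^2Q^2)$, which is at most a constant multiple of the right-hand side of \eqref{eq:cov}. So \eqref{eq:cov} holds for $\wh\Sigma$ as well. The exceptional events have total probability at most $\delta/4+2e^{-\eta N}+\delta/4\le\delta$. \qed

\end{document}
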